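# Reverse Shortest Paths and Fréchet Distance with Shortcuts in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Reverse shortest paths in geometric graphs and the discrete Fréchet distance with one-sided shortcuts have near-linear decision algorithms. These algorithms are sequential, and the known ways of turning them into exact optimization algorithms lose a polynomial factor. We remove that factor. We compute the one-sided Fréchet distance in deterministic $O(n\log^5 n)$ time for any distance function, and unweighted reverse shortest paths in unit-disk graphs in deterministic $O(n\log^6 n)$ time. The previous bounds were $\tilde O(n^{8/7})$ and $\tilde O(n^{9/8})$, both randomized. More generally, we reduce reverse shortest paths in any implicitly given undirected graph to ordinary shortest-path computations. The overhead is $O(\log^6 n)$ for unit lengths and $(\log n)^{O(\log\log n)}$ for arbitrary nonnegative real lengths.

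## 1. Introduction

### The problems

Let $V$ be a set of $n$ objects. Each unordered pair has a real *threshold* $\kappa(u,v)$ and a *length* $w(u,v)\ge0$. The graph $G_x$ consists of the pairs with $\kappa(u,v)\le x$.

Given $s\ne t$ and $\lambda$, the **reverse shortest path problem (RSP)** asks for the least $x$ such that $G_x$ has an $s$–$t$ path of length at most $\lambda$. For unit-disk graphs, $V$ is a planar point set and $\kappa$ is Euclidean distance. The unweighted version has $w=1$ and the weighted version has $w=\kappa$.

In the **discrete Fréchet distance with one-sided shortcuts**, two frogs traverse point sequences $a_1,\dots,a_m$ and $b_1,\dots,b_{m'}$ from start to end, where $n=m+m'$. One frog moves at a time. The first may jump to any later point, and the second only to the next point. The goal is to minimize the largest distance between the frogs.

As in the prior work, we use the real RAM and seek exact answers in time independent of the precision and spread of the input. The notation $\tilde O$ hides polylogarithmic factors, and $O^*$ hides subpolynomial factors.

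### Previous results

Parametric search [16] is efficient when the decision algorithm parallelizes. No efficient parallelization is known for these problems. Binary search by planar distance selection takes $\tilde O(n^{4/3})$ time; see [19, 22] for the latest selection algorithms.

Ben Avraham et al. [3] introduced the *shrink-and-bifurcate* technique and obtained $O(n^{6/5+\varepsilon})$ for the Fréchet problem. RSP was posed by Cabello and Jejčič [4]. Wang and Zhao [21] solved it in unit-disk graphs in deterministic $\tilde O(n^{5/4})$ time, and Kaplan et al. [11] in randomized $O^*(n^{6/5})$ time. Wang and Zhao [22], our starting point, gave a framework with $\tilde O(n^{6/5})$ bounds for both problems.

Chan and Huang [6] obtained the best bounds I know of, shown in the table below. They wrote that near-linear time "at the moment seems far out of reach." Their bounds were still in use in August 2026 [14]. Har-Peled [10] proved matching lower bounds for bifurcation on unstructured trees.

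### New results

| Problem | Previous [6], randomized | This paper |
|---|---|---|
| One-sided Fréchet distance | $\tilde O(n^{8/7})$, in the plane | $O(n\log^5n)$, deterministic, any distance function |
| RSP, unit disks, unweighted | $\tilde O(n^{9/8})$ | $O(n\log^6n)$, deterministic |
| RSP, unit disks, weighted | $\tilde O(n^{8/7})$ | $n(\log n)^{O(\log\log n)}$ |
| RSP, arbitrary disks, unweighted | $O^*(n^{6/5})$ | $\tilde O(n)$ |
| RSP, arbitrary disks, weighted | $O^*(n^{6/5})$ | $n(\log n)^{O(\log\log n)}$ |
| RSP, disjoint segments | $\tilde O(n^{8/7})$, polynomial spread | $\tilde O(n)$, any spread |
| RSP, towers on a 1.5D terrain | $\tilde O(n^{8/7})$ | $\tilde O(n)$ |

New bounds not marked deterministic are expected times of Las Vegas algorithms. Every row attains the optimal exponent $1$.

The table follows from three general theorems, none of which uses distance selection. The first replaces parallelism in parametric search by monotonicity.

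**Theorem 1.** *Suppose a deterministic algorithm accesses a parameter $x$ only through tests "$c\le x$?". It runs for $N$ steps, each consisting of one test and $O(\tau)$ worst-case work. Suppose it is* monotone: *for each $p$, the number of YES answers in the first $p$ steps is nondecreasing in $x$. Then it can be simulated at an unknown value in deterministic $O(\tau N\log^5N)$ time, plus $O(\log^4N)$ comparisons with that value.*

For the other two theorems, let $d_x^U$ denote distance in the induced subgraph $G_x[U]$. For *offsets* $\pi:U\to[0,\infty]$, define

$$D_x^U\pi(v)=\min_{u\in U}\big(\pi(u)+d_x^U(u,v)\big),$$

$$R_x^U\pi(v)=\min\Big\{\pi(v),\ \min_{uv\in G_x[U]}\big(\pi(u)+w(u,v)\big)\Big\}.$$

Thus $D$ is a multi-source shortest-path computation and $R$ is one Bellman–Ford round. Call the instance **$\tau$-searchable** if:

- $\kappa$ and $w$ can be evaluated in $O(\tau)$ time;
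- $D_x^U\pi$ and $R_x^U\pi$, the latter with its minimizers, can be computed in $O(\tau|U|)$ expected time. This must also hold when edges are defined by $\kappa<x$.

**Theorem 2.** *For $w\equiv1$, RSP in a $\tau$-searchable instance can be solved in $O(\tau n\log^6n)$ expected time.*

**Theorem 3.** *For arbitrary real $w\ge0$, RSP in a $\tau$-searchable instance can be solved in $\tau n(\log n)^{O(\log\log n)}$ expected time.*

### Borrowed ideas

Theorem 1 uses the halving strategy of mistake-bounded learning [15] recursively. Theorems 2 and 3 use random pivots to confine unresolved distances to small sets, an idea suggested by Fineman's betweenness reduction [9]. Lemma 4 is a variant of Chan's randomized optimization technique [5].

## 2. Conventions

Extend the real line by $\pm\infty$ and, for each real $c$, a symbol $c^-$ immediately preceding $c$. Running an algorithm at $c^-$ means using strict comparisons with $c$. In particular, $G_{c^-}$ consists of the pairs with $\kappa<c$.

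An *oracle* for a hidden value $\xi$ answers "$c\le\xi$?" for real $c$. We maintain an interval $[\alpha,\beta]\ni\xi$. An informative answer shrinks it to $[c,\beta]$ or $[\alpha,c^-]$.

Suppose a decision algorithm accepts exactly when $x\ge\delta^*$. It provides an oracle for $\delta^*$, since $c\le\delta^*$ exactly when it rejects $c^-$. If the decision is constant on an interval containing $\delta^*$, then the left endpoint of that interval is $\delta^*$. So it suffices to find such an interval.

## 3. Monotone algorithms

We allow *dummy* tests, whose answers are prescribed. Initialization that does not depend on $x$ is performed once and counted separately.

### Proof of Theorem 1

Let $y_p(x)$ be the number of YES answers in the first $p$ steps, and put

$$\Phi_e(x)=\sum_{p\le e}y_p(x).$$

This is a nondecreasing integer function of $x$, bounded by $e^2$. If $\Phi_e(x)=\Phi_e(x')$, monotonicity forces $y_p(x)=y_p(x')$ for all $p\le e$. The two runs then agree for $e$ steps.

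A *$p$-cell* is a maximal set of parameters whose runs agree for $p$ steps. It is an interval, and we keep its endpoints as part of the simulated state. We also log memory writes, so that steps can be undone and redone in $O(\tau)$ time each.

Fix an integer $k=\Theta(\log^2N)$ with $k\ge2$. We define $\mathrm{Advance}(p,\ell,z)$, where $\ell$ is a power of $k$ and $z$ is available only through an oracle. It starts with the state after $p$ steps on $z$ and produces the state after $p+\ell$ steps on $z$.

For $\ell=1$, one oracle call suffices. Otherwise fix $e=p+\ell$, and let $J=[\alpha,\beta]$ be the current $p$-cell. Repeat the following until $p=e$.

1. Compute $\mu=(\Phi_e(\alpha)+\Phi_e(\beta))/2$. Let $g$ denote the least $x\in J$ with $\Phi_e(x)\ge\mu$. We do not compute $g$.
2. Call $\mathrm{Advance}(p,\ell/k,g)$. Let $K$ be the resulting $(p+\ell/k)$-cell, which contains $g$.
3. With at most two calls to the oracle for $z$, determine whether $z$ lies in $K$, to its left, or to its right.
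4. If $z\in K$, replace $J$ by $J\cap K$ and increase $p$ by $\ell/k$. Otherwise a *mistake* has occurred. Undo step 2 and replace $J$ by its part on the side of $K$ that contains $z$.

Throughout, $J$ contains $z$ and lies in the current $p$-cell. This gives correctness.

*The oracle for $g$.* The answer to "$c\le g$?" is YES if $c\le\alpha$ and NO if $c>\beta$. Otherwise $c^-\in J$, and the answer is YES exactly when $\Phi_e(c^-)<\mu$. To evaluate $\Phi_e$ at a point of $J$, return to step $p$, run to step $e$, and restore the interrupted state. This takes $O(\tau\ell)$ time and **does not use the oracle for $z$**.

*The number of mistakes.* Consider the integer $\Phi_e(\beta)-\Phi_e(\alpha)$, which never increases. After a mistake, $J$ lies entirely on one side of $g$, so this integer at least halves. When it is zero, $J$ lies in one $e$-cell and no mistake is possible. Hence there are at most $b=O(\log N)$ mistakes. The procedure makes at most $k+b$ recursive calls and $2(k+b)$ calls to its own oracle.

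*Running time.* Let $T(\ell)$ be the time of Advance, excluding the time to answer its own oracle calls. Then

$$T(\ell)\le(k+b)\,T(\ell/k)+O\big((k+b)^2\tau\ell\big).$$

The depth is at most $\log_2N$, and $(1+b/k)^{\log_2N}=O(1)$. Therefore $T(\ell)=O(\tau\ell k^2\log N)$.

Finally, let $\ell_0$ be the largest power of $k$ not exceeding $N$. Pad the algorithm with dummy YES steps to a multiple of $\ell_0$, at most doubling its length. Apply Advance to the at most $k$ blocks in order. This uses $O(k^2)$ comparisons with the unknown value. ∎

### The one-sided Fréchet distance

Let $d$ be any distance function that can be evaluated in constant time. Put
$$c(i,j)=\max\{d(a_i,b_j),\,d(a_i,b_{j+1})\}.$$
Let $i_j$ be the first frog's position when the second moves from $b_j$ to $b_{j+1}$. The answer is the maximum of $d(a_1,b_1)$, $d(a_m,b_{m'})$ and, if $m'>1$,

$$\delta^*=\min_{i_1\le\dots\le i_{m'-1}}\ \max_j\ c(i_j,j).$$

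The greedy algorithm decides whether $x\ge\delta^*$. It starts at $(i,j)=(1,1)$ and tests $c(i,j)\le x$. It increments $j$ on YES and $i$ on NO. It accepts when $j=m'$ and rejects when $i=m+1$. Extend each run to $n$ steps, using dummy YES answers after acceptance and dummy NO answers after rejection.

After $p$ steps the position is $(1+p-y_p,\,1+y_p)$, and the position determines the next test. Let $x<x'$, and suppose inductively that $y_p(x)\le y_p(x')$. If the inequality is strict, one step cannot reverse it. If equality holds, both runs make the same test, and a YES for $x$ is a YES for $x'$.

The algorithm is therefore monotone, and Theorem 1 gives $O(n\log^5n)$ time.

### Unweighted unit-disk graphs

For $\lambda\ge1$ we have $|st|/n\le\delta^*\le|st|$. Using $O(\log n)$ breadth-first searches of $O(n\log n)$ time each [4, 7], find $\rho$ with $\delta^*\in[\rho,2\rho]$. Restrict $x$ to this interval, and discard points farther than $2n\rho$ from $s$.

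As in [7], we use a grid, here of side $\rho/2$. The points in each square form a clique. For a nonempty square $C$, let $P_C$ be the set of points in squares within distance $2\rho$ of $C$. Then $\sum_C|P_C|=O(n)$. Let $\ell_x(C)$ be the least BFS level of a point in $C$.

Run BFS in rounds $i=0,\dots,n-1$. In round $i$, call $C$ *active* if $\ell_x(C)\in\{i-1,i\}$. All level-$i$ points lie in active squares. Put $M_i=\sum_{C\text{ active}}|P_C|$. The active lists and these sums are maintained as points are reached. A round has two parts.

1. For each unreached point in $\bigcup_{C\text{ active}}P_C$, compute its Euclidean distance to level $i$, and sort these distances. Using a Voronoi diagram, this takes $O(M_i\log n)$ time. Spread the work over exactly $M_i$ steps with dummy YES answers.
2. Test the distances against $x$ in increasing order. Each YES puts a point in level $i+1$, and the first NO ends the round. Use a dummy NO if the list runs out or level $i$ is empty.

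After the last round, pad with dummy YES steps to a common length $O(n)$. The number of YES answers before the NO of round $i$ is

$$\sum_C|P_C|\big([\ell_x(C)\le i]+[\ell_x(C)\le i-1]\big)+\#\{v:1\le \mathrm{level}_x(v)\le i+1\}.$$

This is nondecreasing in $x$. Increasing $x$ can therefore only delay each NO, so the algorithm is monotone. Theorem 1 with $\tau=O(\log n)$ gives $O(n\log^6n)$ time.

## 4. A reduction using random pivots

We now consider a $\tau$-searchable instance, a hidden value $\xi$, and a current interval $[\alpha,\beta]\ni\xi$. Our task is:

> $\mathrm{Fix}(U,\pi)$: shrink the interval until $D_\alpha^U\pi=D_\beta^U\pi$.

Let $\pi_a$ be $0$ at $a$ and $\infty$ elsewhere. After checking feasibility at $x=+\infty$, we can solve RSP by calling $\mathrm{Fix}(V,\pi_s)$ with $\xi=\delta^*$.

Consider one call. Write $N=|U|$ and omit the superscript $U$. A *unit* is $O(\tau N)$ time. All costs below are expectations. The bound for each subroutine holds conditionally on the preceding computation, so expected call counts can be multiplied by these bounds.

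*Brute force* solves Fix by a median-based binary search over all thresholds in $U$. It takes $O(N)$ units and $O(\log n)$ oracle calls.

### Two tools

A condition on intervals is *hereditary* if it passes to every subinterval containing $\xi$.

**Lemma 4.** *Suppose we have $m$ hereditary conditions, a procedure that lists the violated ones, and a procedure that enforces any one of them by shrinking the interval. Then all can be enforced with $O(\log(m+1))$ expected calls to these procedures.*

*Proof.* Choose three violated conditions independently and uniformly. Enforce each, starting from the same current interval and using independent randomness. Intersect the three resulting intervals, and repeat.

Imagine a fourth independent trial. By symmetry, its left endpoint is strictly the largest of the four with probability at most $1/4$. Its right endpoint is strictly the smallest with probability at most $1/4$. If neither happens, its interval contains the intersection of the other three, so its condition holds there.

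Thus each round at least halves the expected number of violated conditions. After $i$ rounds, one remains with probability at most $m2^{-i}$. ∎

**Lemma 5.** *Given $k\le n^{O(1)}$ offset vectors $\phi$, we can enforce $R_\alpha\phi=R_\beta\phi$ for all of them in $O(k\log n)$ units and $O(\log^2n)$ oracle calls.*

*Proof.* Apply Lemma 4 to the conditions $R_\alpha\phi(v)=R_\beta\phi(v)$. Listing the violations takes $O(k)$ units. To enforce one condition, binary search among the thresholds $\kappa(u,v)$, $u\in U$, until $v$ has the same neighbors in $G_\alpha$ and $G_\beta$. This takes one unit and $O(\log n)$ oracle calls. ∎

We will use the following consequence. Compute $\phi=D_\alpha\pi$, keep it fixed, and apply Lemma 5 to it. For the resulting interval and every later one,

$$\phi(u)+w(u,v)\ \ge\ D_\alpha\pi(v)\qquad\text{for every edge }uv\text{ of }G_\beta. \tag{1}$$

Indeed, the left side is at least $R_\beta\phi(v)=R_\alpha\phi(v)$. This is at least $D_\alpha\pi(v)$, because $\phi\ge D_\alpha\pi$.

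### Repairing a set of distances

A *family* is a set of walks that contains all one-vertex walks and is closed under subwalks and reversal. The *cost* of a walk $P$ starting at $u$ is $\pi(u)+w(P)$. Define the *bad set*

$$B(\pi,\mathcal P)=\{v:\ \text{some walk of }\mathcal P\text{ in }G_\beta\text{ ends at }v\text{ with cost}<D_\alpha\pi(v)\}.$$

It can only shrink when the interval shrinks. Write $B(a,\mathcal P)$ for $B(\pi_a,\mathcal P)$.

**Lemma 6 (repair).** *Given $B=B(\pi,\mathcal P)$, we can make this bad set empty with $O(\log n)$ units, $O(\log^2n)$ oracle calls, and one call to Fix on $B$.*

*Proof.* Compute $\phi=D_\alpha\pi$ and apply Lemma 5 to it. Compute $\psi=D_\alpha\pi$ for the new $\alpha$. Then call $\mathrm{Fix}(B,\psi|_B)$, and let $[\alpha,\beta]$ be the final interval.

Consider a walk $P\in\mathcal P$ in $G_\beta$ that ends at $v\in B$. Let $u$ be the first vertex of its longest suffix contained in $B$. The cost of $P$ up to this point is at least $\psi(u)$:

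- If the suffix is all of $P$, that cost is $\pi(u)\ge\psi(u)$.
- Otherwise the preceding vertex $z$ is outside $B$. The prefix ending at $z$ belongs to $\mathcal P$, so it costs at least $\phi(z)$. By (1), $\phi(z)+w(z,u)\ge\psi(u)$.

Hence $P$ costs at least $D_\beta^B\psi(v)=D_\alpha^B\psi(v)\ge D_\alpha\pi(v)$, and $v$ is no longer bad. ∎

### Ladders

Let $r\ge4$ be an integer, and let $[\alpha_0,\beta_0]$ be the current interval. From now on all walks are in $G_{\beta_0}[U]$. A walk in $G_{\alpha_0}[U]$ is *old*.

A walk $P'$ *dominates* $P$ if they have the same endpoints, $w(P')\le w(P)$, and each edge of $P'$ is old or belongs to $P$. For any later $\beta$, if $P$ lies in $G_\beta$, then so does $P'$.

A *ladder of height $h\ge1$ and evaluation cost $E$* is a sequence of families $\mathcal P_0,\dots,\mathcal P_h$ with four properties.

- **(L0)** $|B(a,\mathcal P_0)|\le2N/r$ for every $a\in U$.
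- **(L1)** Each walk of $\mathcal P_{j+1}$ is dominated by a walk of $\mathcal P_j$, or by two walks of $\mathcal P_j$ joined by an edge.
- **(L2)** $\mathcal P_h$ contains all walks.
- **(L3)** For any subinterval, $B(a,\mathcal P_j)$ can be computed in $E$ units.

**Lemma 7.** *Given a ladder with $h\le n^{O(1)}$, we can solve $\mathrm{Fix}(U,\pi)$ using*

- *$O(hEr\log^2n)$ units,*
- *$O(h\log^3n)$ oracle calls, and*
- *$O(h\log n)$ calls to Fix on sets of size at most $2N/r$.*

*The implied constants do not depend on $r$.*

*Proof.* Sample $\Theta(r\log n)$ *pivots* from $U$ independently and uniformly, and discard duplicates.

There are at most $N^2$ different graphs $G_x[U]$. So, as $a$, $j$ and the subinterval vary, there are only $n^{O(1)}$ sets of the forms $B(a,\mathcal P_j)$ and $B(\pi,\mathcal P_h)$. These sets are determined before the sampling. By a union bound, with probability at least $1-n^{-2}$,

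$$\text{each of these sets that contains no pivot has size at most }2N/r. \tag{2}$$

If we are ever about to repair a larger set, we finish by brute force instead. We will see that this happens only when (2) fails, so its expected cost is negligible.

In stage $j=0,\dots,h$, we make $B(a,\mathcal P_j)$ empty for every pivot $a$. We do this by Lemma 4, enforcing individual conditions by Lemma 6. In stage $0$, the sets to be repaired are small by (L0).

At the start of a stage $j\ge1$, first compute $\phi_a=d_\alpha(a,\cdot)$ for every pivot $a$, and apply Lemma 5 to these vectors. We claim that afterwards $B(a,\mathcal P_j)$ contains no pivot.

Consider a walk of $\mathcal P_j$ in $G_\beta$ from $a$ to a pivot $b$. If a walk of $\mathcal P_{j-1}$ dominates it, its length is at least $d_\alpha(a,b)$ by the previous stage. Otherwise it is dominated by a walk $P_1,uv,P_2$ with $P_1,P_2\in\mathcal P_{j-1}$. The previous stage, applied at $a$ and at $b$, gives

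$$w(P_1)\ge\phi_a(u),\qquad w(P_2)\ge d_\alpha(v,b).$$

By (1), the length is at least $d_\alpha(a,v)+d_\alpha(v,b)\ge d_\alpha(a,b)$. This proves the claim. By (2), all sets repaired in stage $j$ are small.

After stage $h$, we have $d_\alpha(b,\cdot)=d_\beta(b,\cdot)$ for each pivot $b$. Hence $D_\alpha\pi(b)=D_\beta\pi(b)$, so $B(\pi,\mathcal P_h)$ contains no pivot. This set equals $\{v:D_\beta\pi(v)<D_\alpha\pi(v)\}$ and is small by (2). One more repair completes Fix.

Each stage uses one application of Lemma 5 to $O(r\log n)$ vectors. It also lists violations $O(\log n)$ times, at $O(Er\log n)$ units each, and performs $O(\log n)$ repairs. Summing gives the stated bounds. ∎

## 5. Unit lengths: proof of Theorem 2

Let $h=\lceil\log_2N\rceil+1$. For $j<h$, let $\mathcal P_j$ consist of the walks with fewer than $2^j$ edges. Let $\mathcal P_h$ contain all walks.

The bad sets of $\mathcal P_0$ are empty. Property (L1) follows by splitting at a middle edge or, in the last step, by removing cycles. For $j<h$,

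$$B(a,\mathcal P_j)=\{v:\ d_\beta(a,v)<\min(2^j,d_\alpha(a,v))\},$$

and for $j=h$ the same formula holds without $2^j$. So this is a ladder with $E=O(1)$.

Direct recursion would call the original oracle too often. We give each subproblem its own cheap oracle instead. Call an instance of Fix on $U$ *local* if its oracle takes $O(\tau|U|)$ time. The initial instance is local. Let $T(N)$ bound the time for local instances of size at most $N$.

All finite offsets and distances that arise are integers below $2n$. Indeed, applying $D^U$ raises the largest finite value by less than $|U|$, and set sizes at least halve along the recursion.

When Lemma 7 requests $\mathrm{Fix}(B,\psi)$, consider

$$\Phi(x)=\sum_{v\in B}\min\{2n,\ D_x^B\psi(v)\}.$$

This is a nonincreasing integer function with values in $[0,2n^2]$. The request is fulfilled when $\Phi(\alpha)=\Phi(\beta)$. Until then, repeat the following.

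1. Put $\mu=(\Phi(\alpha)+\Phi(\beta))/2$. Let $g$ be the least $x$ with $\Phi(x)\le\mu$. It is a threshold, and $\alpha<g\le\beta$.
2. Solve a separate instance of $\mathrm{Fix}(B,\psi)$ whose hidden value is $g$. This instance is local, because $c\le g$ exactly when $\Phi(c^-)>\mu$. The function $\Phi$ is constant on the returned interval, so the left endpoint of that interval is $g$.
3. Ask the caller's oracle whether $g\le\xi$. Replace the current interval by $[g,\beta]$ or $[\alpha,g^-]$ accordingly.

Each iteration at least halves $\Phi(\alpha)-\Phi(\beta)$. A request therefore costs $O(\log n)$ local instances on $B$, together with $O(\log n)$ units. By Lemma 7,

$$T(N)\le O\big(\tau N(r\log^3n+\log^4n)\big)+C\log^3n\cdot T(2N/r),$$

where $C\ge1$ is independent of $r$. Choose $r=\lceil4C\log^3n\rceil$, and use brute force for $N\le r$. The expected total size of the subproblems at least halves at each level. Hence $T(n)=O(\tau n\log^6n)$. ∎

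## 6. Real lengths: proof of Theorem 3

Two things change with real lengths. Doubling the length of a walk may take arbitrarily many stages, and there is no integer potential $\Phi$. The next lemma handles the first difficulty.

**Lemma 8.** *For $4\le r\le n$, after shrinking the interval with $O(\log^3n)$ units and oracle calls, we obtain a ladder of height $O(\log^2n)$ and evaluation cost $O(r^3)$.*

*Proof.* **A common spanning forest.** Run Borůvka's algorithm as follows. In each round, number the current components in binary. For each bit position and bit value, form the offset vector that is $0$ on the components with that value and $\infty$ elsewhere. Apply Lemma 5 to these $O(\log n)$ vectors.

For each component with an outgoing edge in $G_\beta$, the minimizers of $R_\alpha$ now supply a shortest such edge, and this edge lies in $G_\alpha$. Both properties persist as the interval shrinks. Add these edges. Any cycle they form on the components has edges of equal length, and we omit one of them.

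After $O(\log n)$ rounds we have an interval $[\alpha_0,\beta_0]$ and a minimum spanning forest $F$ of $G_{\beta_0}[U]$ whose edges are all old.

**Clusters.** For $0\le\sigma<\infty$, a *$\sigma$-cluster* is a component of $F$ after deleting the edges longer than $\sigma$. The only $\infty$-cluster is $U$. We use two facts.

- **(C1)** A walk of length at most $\sigma$ stays in one $\sigma$-cluster. This holds because $F$ is a minimum spanning forest.
- **(C2)** A walk of length at least $N\sigma$ with both ends in one $\sigma$-cluster is dominated by an old walk, namely the path in $F$.

A cluster is *big* if it has more than $N/r$ vertices. For each $\sigma$ there are fewer than $r$ big $\sigma$-clusters. Let $f(v)\in[0,\infty]$ be the least $\sigma$ for which $v$ lies in a big $\sigma$-cluster.

Using quantiles of $f$, choose $-1=\sigma_0<\sigma_1<\dots<\sigma_q=\infty$, with $\sigma_1\ge0$ and $q\le r+1$, such that each *slab* $\{v:\sigma_i<f(v)<\sigma_{i+1}\}$ has at most $N/r$ vertices. For $0\le i<q$, put $U_i=\{v:f(v)>\sigma_i\}$.

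**First part of the ladder.** For $0\le j\le J=\lceil2\log_2N\rceil$, let $\mathcal L_j$ consist of

- all old walks, and
- all walks that, for some $i$, lie in $U_i$ and have length less than $2^j\sigma_{i+1}$.

We check (L0) for $\mathcal L_0$. Old walks make no vertex bad. Any other walk of $\mathcal L_0$ from $a$ lies in some $U_i$ and has length $\ell<\sigma_{i+1}$. By (C1), it stays in the $\ell$-cluster of $a$.

If this cluster is not big, the walk lies in the largest non-big cluster containing $a$. If it is big, every vertex of the walk has $\sigma_i<f\le\ell<\sigma_{i+1}$, so the walk lies in the slab containing $a$. Thus at most $2N/r$ vertices are bad.

For (L1), consider a walk of length in $[L,2L)$. Removing the edge at which its length first reaches $L$ leaves two walks of length less than $L$.

For (L3), compute $d_\alpha(a,\cdot)$, and $d_\beta^{U_i}(a,\cdot)$ for each $U_i$ containing $a$. This takes $O(r)$ units.

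**Second part of the ladder.** For $0\le i<j\le q$, an *$(i,j)$-region* is a set $C\cap U_i$, where $C$ is a big $(N\sigma_j)$-cluster. Let $\mathcal R_l$ consist of the $(i,j)$-regions with $i$ divisible by $2^l$ and $j=\min(i+2^l,q)$. It has $O(r^2)$ members.

Let $\mathcal Q_{l,k}$ be the family of walks made of at most $k$ pieces joined by edges, where each piece is old or lies in one region of $\mathcal R_l$. We need three facts.

*(a) Every walk of $\mathcal Q_{0,1}$ is dominated by a walk of $\mathcal L_J$.* A walk in an $(i,i+1)$-region belongs to $\mathcal L_J$ if its length is less than $N^2\sigma_{i+1}$. Otherwise (C2) applies.

*(b) Every walk of $\mathcal Q_{l,2k}$ consists of at most two walks of $\mathcal Q_{l,k}$ joined by an edge.* This follows from the definition.

*(c) Every walk of $\mathcal Q_{l+1,1}$ is dominated by a walk of $\mathcal Q_{l,2r}$.* This is clear for old walks. Let $P$ lie in an $(i,j)$-region $C\cap U_i$ of $\mathcal R_{l+1}$, and put $m=i+2^l$. If $m\ge j$, this region already belongs to $\mathcal R_l$. Otherwise $\sigma_m$ is finite, and all $(i,m)$-regions and $(m,j)$-regions belong to $\mathcal R_l$.

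Scan $P$. On reaching a vertex of a big $\sigma_m$-cluster, take the subwalk from there to the last visit to that cluster as an *inner piece*. Continue scanning after it. Each cluster starts at most one inner piece, so there are fewer than $r$ inner pieces.

The remaining pieces, at most $r$ in number, avoid all big $\sigma_m$-clusters. They therefore lie in the $(m,j)$-region $C\cap U_m$.

An inner piece of length at least $N\sigma_m$ can be replaced by an old walk, by (C2). A shorter inner piece stays in one $(N\sigma_m)$-cluster $C'$, by (C1). This cluster is big because it contains a big $\sigma_m$-cluster. So the piece lies in the $(i,m)$-region $C'\cap U_i$. This proves (c).

Let $K$ be the least power of two that is at least $2r$. Our ladder is

$$\mathcal L_0,\dots,\mathcal L_J,\quad \mathcal Q_{0,1},\mathcal Q_{0,2},\mathcal Q_{0,4},\dots,\mathcal Q_{0,K},\quad \mathcal Q_{1,1},\dots,\mathcal Q_{1,K},\quad\dots$$

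It ends at the first $\mathcal Q_{l,1}$ with $2^l\ge q$. This last family contains all walks, because the $(0,q)$-region is $U$. Facts (a)–(c) give (L1). The height is $O(\log N+\log^2r)$.

It remains to check (L3) for $\mathcal Q_{l,k}$. Define the operator

$$A\phi=\min\Big\{D_{\alpha_0}\phi,\ \min_{S\in\mathcal R_l}D_\beta^S\phi\Big\},$$

where $D_\beta^S\phi$ is $\infty$ outside $S$. It appends one piece to a walk. The vector $A(R_\beta A)^{k-1}\pi_a$ gives the shortest lengths of walks of $\mathcal Q_{l,k}$ in $G_\beta$ from $a$.

The operator $R_\beta$ also lets consecutive pieces share an endpoint. This adds no new walks, because the shared vertex can be removed from the later piece. Computing the vector takes $O(kr^2)=O(r^3)$ units. ∎

Since no integer potential is available, every recursive call will use the original oracle, at cost $O(\tau n)$. We compensate by making the recursion very shallow: smaller subproblems can afford more pivots.

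Assume $n\ge4$. If $N\le\sqrt n$, use brute force, which takes $O(\tau n\log n)$ time. Otherwise put

$$\eta=n/N,\qquad r=\max\{4,\lfloor\eta^{1/4}\rfloor\}.$$

By Lemmas 7 and 8, the call uses $O(r^4\log^4n)$ units, $O(\log^5n)$ oracle calls and $O(\log^3n)$ recursive calls. Since $r^4N=O(n)$, its own time, including oracle calls, is $O(\tau n\log^5n)$.

We have $r/2\ge\max\{2,\eta^{1/4}/4\}\ge\eta^{1/12}$. Thus each recursive call has ratio

$$\eta'\ge\eta r/2\ge\max\{2\eta,\ \eta^{13/12}\}.$$

The recursion depth is therefore $O(\log\log n)$, and the expected number of calls is $(\log n)^{O(\log\log n)}$. This proves Theorem 3. ∎

## 7. The geometric instances

It remains to verify searchability. The structures below handle $x=c^-$ by using strict inequalities.

### Unit lengths

Suppose a structure on $U$ supports deletions and the following query: given a deleted vertex, return a remaining neighbor in $G_x$, if there is one. Suppose that building it and performing $O(|U|)$ operations takes $O(\tau|U|)$ expected time, where $\tau\ge\log n$. Then the instance is $\tau$-searchable.

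To compute $R_x\pi$, start with the values $\pi$ and process the vertices $u$ in increasing order of $\pi(u)$. Delete $u$ if it is still present. Then find and delete each remaining neighbor $v$, giving it the value $\min\{\pi(v),\pi(u)+1\}$.

To compute $D_x\pi$, do the same with the current values in place of $\pi$, using a priority queue. Both procedures are correct because the first processed neighbor of a vertex makes the best offer.

**Disks.** Here $\kappa(u,v)=|c_uc_v|-\rho_u-\rho_v$, for centers $c_u$ and radii $\rho_u$. Planar additively weighted nearest neighbors can be maintained under insertions and deletions in polylogarithmic amortized expected time per operation [12]. Using weights $-\rho_u$ gives the required structure.

**Disjoint segments.** Here $\kappa$ is the distance between segments. Agarwal et al. [1] maintain disjoint segments under updates and nearest-segment queries in polylogarithmic amortized time. They require the query segments to come from a pairwise disjoint set and to avoid the stored segments. Our queries satisfy both requirements.

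**Towers on a terrain.** The objects are points on a monotone polygonal chain, and $n$ includes the size of the chain. Two points are adjacent in $G_x$ if the tips of towers of height $x\ge0$ at these points see each other. Thus $\kappa(u,v)$ is the greatest height of the terrain above the segment $uv$. A balanced tree of upper hulls, built once, evaluates $\kappa$ and answers tangent queries on subchains in polylogarithmic time.

For neighbor queries (compare [13]), build a balanced tree on $U$ in left-to-right order. Consider a node with vertical separating line $\ell$. Use a tangent query to find the lowest height $y_u$ on $\ell$ visible from each tip $u$. Tips $u,v$ on opposite sides see each other exactly when their segment meets $\ell$ at height at least $\max(y_u,y_v)$.

For a query $u$ and stored tips with $y_v\le y_u$, this is a halfplane query on the tips $v$. For $y_v>y_u$, it asks whether $u$ lies on or above a line determined by $v$, which is a halfplane query in the dual plane. A secondary tree ordered by $y_v$, storing dynamic convex hulls [17], gives polylogarithmic time per operation.

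Theorem 2 now gives $\tilde O(n)$ expected time for all three problems.

**Balls in $\mathbb R^3$.** For $x\ge0$, the condition $|c_uc_v|^2\le(\rho_u+\rho_v+x)^2$ is linear in the point $(c_v,\rho_v,|c_v|^2-\rho_v^2)\in\mathbb R^5$. Dynamic halfspace reporting in $\mathbb R^5$ supports $O(N)$ updates and one-witness queries in $O(N^{4/3+\varepsilon})$ total time [2].

So Theorem 2 also solves unweighted RSP for arbitrary balls in $O(n^{4/3+\varepsilon})$ expected time. For comparison, Katz, Saban and Sharir [18] give $O^*(n^{4/3})$ for BFS and $O^*(n^{56/39})$ for RSP.

### Weighted disks

Let $\kappa$ be as for disks above, and let $w(u,v)=|c_uc_v|$. Weighted unit-disk graphs are the case in which all radii are zero.

We first need a dynamic structure that, given $v$, minimizes $\pi(u)+w(u,v)$ over the stored neighbors $u$ of $v$. Such constrained queries appear in [11]. Here is a short construction using an observation of Wang and Xue [20].

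Store the disks in a weight-balanced tree ordered by $\pi(u)+\rho_u$, omitting those with infinite offset. Each node holds two structures from [12], with additive weights $-\rho_u$ and $\pi(u)$. The structures of the first kind locate the earliest neighbor $p$ of $v$. Those of the second kind find the disk $u$, among $p$ and all later disks, that minimizes $\pi(u)+|c_uc_v|$. Then

$$|c_uc_v|-\rho_u=\big(\pi(u)+|c_uc_v|\big)-\big(\pi(u)+\rho_u\big)\le|c_pc_v|-\rho_p.$$

So $u$ is itself a neighbor of $v$, and hence the best one. All operations take polylogarithmic amortized expected time. This computes $R_x\pi$ in $\tilde O(|U|)$ time.

For $D_x\pi$, run Dijkstra's algorithm. It needs the adjacent pair of a settled vertex $u$ and an unsettled vertex $v$ that minimizes $\mathrm{label}(u)+w(u,v)$. This value is compared with the least offset of an unsettled vertex.

Eppstein's theorem [8] maintains the minimum of any function on pairs from two dynamic sets, with polylogarithmic amortized overhead, given dynamic best-partner structures in both directions. The structure above supplies both, using zero offsets on the unsettled side and treating nonadjacent pairs as having value $\infty$.

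Thus $\tau$ is polylogarithmic, and Theorem 3 gives the two weighted rows of the table. For disjoint disks with $w=\kappa$, the same argument applies with the order $\pi(u)$ and second weights $\pi(u)-\rho_u$.

## 8. What remains open

For real lengths the overhead is $n^{o(1)}$ but not polylogarithmic. Theorems 2 and 3 are randomized, and I do not know whether they can be derandomized. Our methods avoid distance selection and do not improve its $O(n^{4/3})$ bound [19].
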